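\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Relaxation of inhomogeneous TAZRP and TASEP]
{Mixing time and spectral gap of inhomogeneous\\
multispecies totally asymmetric processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{center}{\bf Abstract}\end{center}
The $n$-species totally asymmetric zero range process with species dependent
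rates, introduced by Kuniba, Maruyama and Okado, and the corresponding exclusion
process have explicitly known steady states on a ring.
We determine how fast these steady states are reached.
For every $n$, all positive rates and all positive densities,
the mixing time on $L$ sites is of order $L^{3/2}$,
the spectral gap is of order $L^{-3/2}$, and there is no cutoff.
The upper and lower bounds match up to constant factors.

\vspace{0.5cm}

\section{Introduction}\label{sec:intro}

Zero range and exclusion processes with several species of particles are
basic examples of driven systems with more than one conservation law.
Kuniba, Maruyama and Okado \cite{KMO} introduced a zero range process on a ring,
the $n$-iTAZRP, in which each of $n$ species has its own hopping rate,
and they found its steady state.
Its sister model is the exclusion process of Lam and Williams \cite{LW},
called $n$-iTASEP below, whose steady state was obtained in \cite{AL,AM}.
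Both solutions extend the multiline queues of \cite{FM}.
Neither tells how long it takes to reach the steady state.
Nonlinear fluctuating hydrodynamics \cite{FSS} suggests a time of order $L^{3/2}$
on $L$ sites, which is the dynamical exponent of the
Kardar--Parisi--Zhang (KPZ) class.

For one species much is known.
Gwa and Spohn \cite{GS} found an eigenvalue with real part of order $L^{-3/2}$
by the Bethe ansatz.
Schmid and Sly \cite{SS} proved that the TASEP on a ring, at positive density,
mixes in a time of order $L^{3/2}$.
Scaling limits on this time scale are studied in \cite{BL,BLL,ACS}.
For several species with equal rates, the exponent $3/2$ was derived in \cite{AKSS}
from the Bethe ansatz and a conjectural identification of the leading eigenvalue.
Fluctuation results for two species on the infinite line
can be found in \cite{CGHSU,FG}.
When the rates are equal, merging species decomposes the process into
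$n$ coupled one-species processes.
When they differ, this reduction is not available, and to our knowledge
the order of neither the mixing time nor the gap has been determined.

Here we prove that the dynamical exponent is $3/2$ in both senses, for both models,
for every $n$, and for arbitrary positive rates and densities.
The proof of the upper bound on the mixing time has three parts.
First, each of the $n$ normal modes carries an explicit martingale and an explicit
exponential supermartingale, which control it from any initial configuration.
Second, these estimates show that after a time of order $L^{3/2}$ the last species
is trapped between two stationary configurations that differ by $O(\sqrt L)$ particles.
Third, the formula for the steady state shows that with positive probability
all these extra particles lie in one deep valley of the height profile.
The dynamics forgets the contents of such a valley exactly.

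Several ingredients have precedents.
The martingale is a discrete relative of the expression through a pair of
Brownian bridges used for the periodic KPZ equation in \cite{GK}, and its proof is a
form of the cycle lemma \cite{DM}.
The supermartingale adapts to the ring the identity of Rains \cite{R}
and of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}.
That both survive the reordering of species was suggested by the
interchangeability of queues \cite{W,BEMSS}.
Comparison through crossing geodesics, and its use with two nearby stationary profiles,
are taken from last passage percolation \cite{CP,BBS}.
The clustering of second class particles goes back to \cite{DJLS}.
The eigenvalue used for the lower bound is that of \cite{GS,GM}, and we
claim no novelty for it.

Section \ref{sec:def} defines the processes and states the result.
Section \ref{sec:fl} estimates the normal modes.
Section \ref{sec:ss} extracts what we need from the steady state.
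Section \ref{sec:co} constructs the coupling, and
Section \ref{sec:be} exhibits a slow eigenvalue.
Section \ref{sec:d} lists what remains open.
The main result is Theorem \ref{th:main}. Its central part is
Theorem \ref{th:co}, which rests on Theorem \ref{th:fl} and Proposition \ref{pr:val}.

We write $[i,j]$ for an interval of integers and $\osc f=\max f-\min f$.
Positive constants $c,C$ and those implied by $O(\cdot)$ depend only on $n$, the rates,
the number $\kappa$ in (\ref{adm}) and constants that have already been fixed.
The size $L$ is always assumed to be large in terms of these.

\section{$n$-$\mathrm{i}$TAZRP and $n$-$\mathrm{i}$TASEP}\label{sec:def}

\subsection{Definition of the processes}
Fix rates $w_1,\ldots,w_n>0$.
The ring $\Z_L$ carries $m_a\ge1$ particles of species $a\in[1,n]$.
Put $\rho_a=m_a/L$ and $\ell_k=m_1+\cdots+m_k$.
The bond $y$ joins the sites $y$ and $y+1$.

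In the $n$-iTAZRP a site may hold any number of particles.
If their species are $\beta_1\le\cdots\le\beta_s$, then for each $i\in[1,s]$
the particles $\beta_i,\ldots,\beta_s$ hop together to the right adjacent site
at rate $w_{\beta_i}$.
This is the mirror image of the process in \cite{KMO}.

In the $n$-iTASEP a site holds at most one particle.
A particle of species $a$ exchanges places with the content of the left adjacent site
at rate $w_a$, provided that this content is a hole or a particle of larger species.

In both models, erasing the species larger than $k$ leaves the $k$-species
process with rates $w_1,\ldots,w_k$.
We fix $\kappa>0$ and consider the sectors with
\begin{equation}\label{adm}
\kappa\le\rho_a\le\kappa^{-1}\quad(a\in[1,n]),\qquad
\text{and for the iTASEP also}\quad \rho_1+\cdots+\rho_n\le1-\kappa .
\end{equation}

\subsection{Relaxation to the steady state}
Let $\cL$ be the generator in a sector, $P_t=e^{t\cL}$, and $\pi$ the steady state. Put
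\begin{align*}
d(t)&=\max_\sigma\|P_t(\sigma,\cdot)-\pi\|_{\mathrm{TV}},\qquad
t_{\mathrm{mix}}(\delta)=\inf\{t\mid d(t)\le\delta\},\\
\mathrm{gap}&=\min\{-\mathrm{Re}\,E\mid E\ne0\text{ is an eigenvalue of }\cL\}.
\end{align*}

\begin{theorem}\label{th:main}
There are $c,C,L_0>0$, depending only on $n,w_1,\ldots,w_n$ and $\kappa$, such that
for the $n$-$\mathrm{iTAZRP}$ and the $n$-$\mathrm{iTASEP}$ in every sector
(\ref{adm}) with $L\ge L_0$,
\begin{gather*}
\tfrac12\exp\bigl(-Ct/L^{3/2}\bigr)\le d(t)\le 2\exp\bigl(-ct/L^{3/2}\bigr)
\qquad(t\ge0),\\
cL^{-3/2}\le\mathrm{gap}\le CL^{-3/2}.
\end{gather*}
\end{theorem}

The proof is completed at the end of Section \ref{sec:be}.

\begin{remark}
The theorem shows that $t_{\mathrm{mix}}(\delta)$ is of order $L^{3/2}\log(1/\delta)$
uniformly in $\delta\le1/4$. In particular there is no cutoff.
A lower bound on the densities is needed:
if $m_1=1$, the particle of species $1$ is a random walk on $\Z_L$, and mixing
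takes a time of order at least $L^2$.
\end{remark}

\subsection{Normal modes}
The following notation lets us treat the two models together:
\begin{equation*}
\bigl(b,\,u_a,\,\ve(z)\bigr)=
\begin{cases}(0,\;w_a,\;z)&\text{for the iTAZRP},\\
(1,\;1/w_a,\;-1/z)&\text{for the iTASEP},\end{cases}
\qquad
\psi_a(\zeta)=\frac{w_a}{\zeta-\ve(u_a)} .
\end{equation*}
For $\zeta>\ve(u_a)$ the function $\psi_a$ is positive and decreasing with $\psi_a''>0$, and
\begin{equation}\label{mean}
\psi_a(\ve(z))=b+\frac{u_a}{z-u_a}\qquad(z>u_a).
\end{equation}
The last fraction is the mean of the geometric law on $\Z_{\ge0}$ with ratio $u_a/z$.
Define $\zeta_k>\max_{a\le k}\ve(u_a)$ and the currents $j_1,\ldots,j_n$ by
\begin{equation}\label{zj}
\sum_{a\le k}\rho_a\psi_a(\zeta_k)=1,\qquad
\sum_{a\le k}j_a\psi_a(\zeta_k)=\zeta_k\qquad(k\in[1,n]).
\end{equation}
Equations of this type for the two-species TASEP are found in \cite{CZ}.
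The solution is unique, it is smooth in the densities, and $\zeta_1<\cdots<\zeta_n$.
For the iTASEP one has $\psi_a(0)=1$ and hence $\zeta_k<0$.
So in both models $\zeta_k=\ve(z_k)$ with $z_k>\max_{a\le k}u_a$.

Let $N=(N_1,\ldots,N_n)$ be the counting function on the bonds $y\in\Z$ of the
universal cover. Thus $N(0,0)=0$, and $N_a(y,t)-N_a(y-1,t)$ is the number of
particles of species $a$ at site $y$ and time $t$.
Whenever such a particle crosses the bond $y$ modulo $L$, the value $N_a(y,t)$
decreases by one if it moves right and increases by one if it moves left.
The centered counting functions and the {\em normal modes} are
\begin{equation}\label{H}
\begin{split}
\hat N_a(y,t)&=N_a(y,t)-\rho_ay+j_at,\\
H_k(y,t)&=-\sum_{a\le k}\psi_a(\zeta_k)\hat N_a(y,t)
=y-\sum_{a\le k}\psi_a(\zeta_k)N_a(y,t)-\zeta_kt .
\end{split}
\end{equation}
They are $L$-periodic in $y$.
The triangular map $(\hat N_a)\mapsto(H_k)$ and its inverse are bounded.

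\begin{example}
For the iTAZRP, $\zeta_1=w_1(1+\rho_1)$ and $j_1=w_1\rho_1(1+\rho_1)$.
For the iTASEP, $\zeta_1=-w_1(1-\rho_1)$ and $j_1=-w_1\rho_1(1-\rho_1)$.
In both models $H_2$ is a multiple of $\hat N_1+\hat N_2$ only if $w_1=w_2$.
\end{example}

\begin{lemma}\label{le:cv}
One has $\partial^2j_n/\partial\rho_n^2>0$.
\end{lemma}
\begin{proof}
Put $s_a=j_a/\rho_a$ and
$F_k(\zeta,v)=\zeta-v+\sum_{a\le k}\rho_a(v-s_a)\psi_a(\zeta)$.
By (\ref{zj}), $F_k(\zeta_k,v)=0$ for all $v$.
The derivative $\partial_\zeta F_k(\zeta_k,v)$ is affine and strictly decreasing in $v$.
Let $v_k$ be its zero. We claim that $s_1<v_1<s_2<\cdots<s_n<v_n$.

Since $F_1(\zeta,s_1)=\zeta-s_1$ has positive derivative, $s_1<v_1$.
Suppose the claim holds up to $v_{k-1}$.
Then $F_{k-1}(\cdot,v_{k-1})$ is strictly convex with a double zero at $\zeta_{k-1}$,
so it is positive at $\zeta_k$.
The function $v\mapsto F_{k-1}(\zeta_k,v)$ is strictly decreasing by (\ref{zj}).
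It vanishes at $s_k$ because $F_{k-1}(\cdot,s_k)=F_k(\cdot,s_k)$.
Hence $s_k>v_{k-1}$.
Now $F_{k-1}(\cdot,s_k)$ is strictly convex with zeros $\zeta_{k-1}<\zeta_k$.
Its derivative at $\zeta_k$ is therefore positive, which means $s_k<v_k$.

Replace $\rho_n$ by $\rho_n+\delta$, and let $\zeta(\delta)$ and $j(\delta)$ be the
new values of $\zeta_n$ and $j_n$. With the original $F_n$, (\ref{zj}) gives
\[
j(\delta)-j_n-v_n\delta=F_n(\zeta(\delta),v_n)/\psi_n(\zeta(\delta)).
\]
By the claim, $F_n(\cdot,v_n)$ has positive second derivative at its double zero $\zeta_n$.
Since $\zeta'(0)>0$, the lemma follows.
\end{proof}

\section{Fluctuation of the normal modes}\label{sec:fl}

Put $\Delta_k(t)=\max_yH_k(y,t)-\max_yH_k(y,0)$.

\begin{theorem}\label{th:fl}
For every initial configuration, every $k\in[1,n]$ and every $t\ge0$,
\[
\E|\Delta_k(t)|\le C\bigl(\sqrt L+t/L\bigr).
\]
\end{theorem}

We begin with a standard estimate.
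Consider independent geometric variables of boundedly many colors, with between $cL$ and $CL$
variables of each color. The ratio depends only on the color and lies in $[c,1-c]$.
A {\em run} is a cyclic interval of variables of one color, and its {\em excess} is its
sum minus its unconditioned mean.
Let $\Xi$ be the largest absolute value of an excess and $G$ the sum of all the variables.

\begin{lemma}\label{le:geo}
If $G_0\in\Z$ and $|G_0-\E G|\le C$, then $\E[\,\Xi\mid G=G_0]\le C\sqrt L$.
If $G_0=\E G$, then moreover, for each variable $g$,
\[
\frac{\PP(G=G_0\pm1)}{\PP(G=G_0)}=1+O(L^{-1}),\qquad
\E[\,g\mid G=G_0]=\E g+O(L^{-1}).
\]
\end{lemma}
\begin{proof}
By the local limit theorem, $\PP(G=G_0)\ge cL^{-1/2}$.
Take the first or the second half of the variables of one color.
The sum of all other variables has atoms of size $O(L^{-1/2})$, so conditioning changes
the law of this half by a bounded density.
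Doob's inequality for its partial sums gives the first assertion.

The function $\chi(s)=\E e^{is(G-\E G)}$ satisfies $|\chi|\le e^{-cLs^2}$ and
$|\mathrm{Im}\chi|\le CL|s|^3|\chi|$ on $[-\pi,\pi]$.
For smooth $f$ with $f(-s)=\overline{f(s)}$, the integral of $(f-f(0))\chi$ is real.
It is thus bounded by $C\int(s^2+Ls^4)e^{-cLs^2}ds=O(L^{-3/2})$.
Apply this to $f=e^{\mp is}$ and to $f=\E[ge^{isg}]/\E[e^{isg}]$, and use Fourier inversion.
\end{proof}

\subsection{A dual functional}
The species up to $k$ are autonomous. So in this and the next two subsections we may take $k=n$.
We write $\ell,z,\zeta$ for $\ell_n,z_n,\zeta_n$, and put
$m=(m_a)$ and $\psi=(\psi_a(\zeta))$.

An array $g(a,l)\in\Z_{\ge0}$ $(a\in[1,n],\,l\in\Z)$ and an integer $Y(0)$
determine a function $Y:\Z^n\to\Z$ through
$Y(q+e_a)-Y(q)=b+g(a,q_a)$.
We pair it with a counting function $N$ by
\begin{equation}\label{M}
M=\sup_{y\in\Z}\bigl(y-Y(N(y))\bigr).
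\end{equation}

Number the particles on the universal cover by $i\in\Z$ from left to right, and within a
site in increasing order of species.
Let $a(i)$ be the species of particle $i$ and $X_i+1$ its site.
Let $q(i)$ be the lattice path with steps $q(i+1)-q(i)=e_{a(i)}$ such that $N(y)=q(i)$
when $i$ is the first particle to the right of the bond $y$.
Put $g_i=g(a(i),q_{a(i)}(i))$, which lists each entry of the array once, and put
$Z_i=X_i-Y(q(i))$. Since $Y$ is nondecreasing,
\begin{equation}\label{Z}
M=\sup_iZ_i,\qquad Z_{i+1}-Z_i=(X_{i+1}-X_i-b)-g_i\ge-g_i .
\end{equation}
We call $i$ a {\em maximizer} if $Z_i=M$.

\begin{lemma}\label{le:M}
Suppose that $M$ is finite.
\begin{enumerate}
\item In the iTAZRP the transitions are indexed by $i$ modulo $\ell$ and have the rates $w_{a(i)}$.
The transition $i$ raises $M$ by one if some maximizer is congruent to $i$.
Otherwise it leaves $M$ unchanged.
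\item In the iTASEP, suppose that all maximizers are congruent to $i$ modulo $\ell$.
Then particle $i$ has a hole on its left, and its jump lowers $M$ by one.
In no other case does a transition change $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The transition moves particle $i$ and its successors on the same site.
It replaces $N(X_i+1)$ by $q(i)$, so it raises the term $y=X_i+1$ of (\ref{M}) to $Z_i+1$.
The same happens in every period.

(2) Suppose that two particles exchange places across the bond $y$. Both before and after,
the term $y$ of (\ref{M}) is at most the term $y-1$, so $M$ does not change.
A jump of particle $i$ into a hole lowers $Z_{i'}$ by one exactly for $i'\equiv i$.
If $i$ has no hole on its left, then $Z_{i-1}\ge Z_i$ by (\ref{Z}).
\end{proof}

\subsection{A martingale}
Put $G_0=L-b\ell$. Consider the periodic arrays, $g(a,l+m_a)=g(a,l)$, with
$g_1+\cdots+g_\ell=G_0$, and take $Y(0)=0$. Then $Z$ is $\ell$-periodic.
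Let $\langle\cdot\rangle$ be the average with weights $\prod_{i=1}^\ell u_{a(i)}^{g_i}$.
It depends only on $m$, since it describes geometric variables with ratios $u_a/z$
conditioned to have the sum $G_0$.
By (\ref{mean}) and (\ref{zj}), $G_0$ is the mean of this sum.
Define
\[
V(N)=\langle M\rangle .
\]
Let $h_G$ be the complete symmetric polynomial of degree $G$ in $u_{a(1)},\ldots,u_{a(\ell)}$.

\begin{proposition}\label{pr:V}
The function $\cL V$ is constant. It equals $h_{G_0+1}/h_{G_0}$ for the iTAZRP and
$-h_{G_0-1}/h_{G_0}$ for the iTASEP. Moreover
\[
\cL V=\zeta+O(L^{-1}),\qquad
V(N)=\max_y\bigl(y-\psi\cdot N(y)\bigr)+O\bigl(\sqrt L+|N(0)|/L\bigr).
\]
\end{proposition}
\begin{proof}
Consider the iTAZRP.
For a periodic array $g'$ with sum $G_0+1$ one has $Z'_{i+\ell}=Z'_i-1$.
The integer sequence $\max_{i'\ge i}Z'_{i'}$ therefore drops exactly once per period.
So there is exactly one $i$ modulo $\ell$ with $Z'_i>Z'_{i'}$ for all $i'>i$, and
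$g'_i\ge1$ by (\ref{Z}).
If $g'$ arises from $g$ by adding one to $g_i$ in every period, this property of $i$
holds if and only if $i$ is a maximizer for $g$.
Hence the pairs of an array $g$ and a maximizer $i$ modulo $\ell$ correspond bijectively
to the arrays $g'$. The weight is multiplied by $u_{a(i)}=w_{a(i)}$, and
Lemma \ref{le:M} gives $\cL V=h_{G_0+1}/h_{G_0}$.

Consider the iTASEP. For an array $g'$ with sum $G_0-1$ there is likewise exactly one
$i$ modulo $\ell$ with $Z'_i>Z'_{i'}$ for all $i'<i$.
Adding one to $g'_i$ is a bijection onto the arrays $g$ whose maximizer is unique modulo $\ell$,
and this maximizer is $i$.
The weight is multiplied by $1/w_{a(i)}$, so $\cL V=-h_{G_0-1}/h_{G_0}$.

The probability that the unconditioned sum equals $G$ is proportional to $h_Gz^{-G}$.
Thus Lemma \ref{le:geo} gives $\cL V=\ve(z)+O(L^{-1})$.
It also gives $\langle Y(q)\rangle=\psi\cdot q+O(|q|/L)$, which we use for $q=N(0)$.
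Finally, in (\ref{M}) we may restrict $y$ to $[0,L-1]$, and there
$Y(N(y))-Y(N(0))$ differs from $\psi\cdot(N(y)-N(0))$ by at most $n\,\Xi$.
\end{proof}

\begin{example}
Take the $2$-iTAZRP with $L=2$ and $m=(1,1)$, so that $g_1+g_2=2$.
If both particles share a site, then $Z_2-Z_1=-g_1$ and
$h_2\,\cL V=w_1h_2+w_2^3$.
If they do not, then $Z_2-Z_1=1-g_1$ and
$h_2\,\cL V=w_1(w_1^2+w_1w_2)+w_2(w_1w_2+w_2^2)$.
Both expressions equal $h_3(w_1,w_2)$.
\end{example}

\subsection{An exponential supermartingale}
Let $\lambda=K_0/\sqrt L$, where $K_0$ is a large constant fixed below.
The function $\theta\mapsto1-\sum_a\rho_a\psi_a(\ve(e^\theta))$ vanishes at $\log z$ and has
positive derivative there.
So its average vanishes over an interval $\log z_-\le\theta\le\log z_+$ of length $\lambda$
whose midpoint is $\log z+O(\lambda^2)$.
Let $\tilde\psi_a$ and $\tilde\zeta$ be the averages of $\psi_a(\ve(e^\theta))$ and
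$\ve(e^\theta)$ over this interval. Then
\begin{equation}\label{til}
\tilde\psi\cdot m=L,\quad \tilde\psi=\psi+O(L^{-1}),\quad\tilde\zeta=\zeta+O(L^{-1}),\quad
e^{-\lambda\tilde\psi_a}=e^{-\lambda b}\,\frac{1-u_a/z_-}{1-u_a/z_+}.
\end{equation}

Define a $\sigma$-finite measure $\mu$ on the functions $Y$, no longer periodic, as follows.
The value $Y(0)\in\Z$ has the weight $e^{\lambda Y(0)}$.
The $g(a,l)$ are independent and geometric, with ratio $u_a/z_+$ for $l<0$
and $u_a/z_-$ for $l\ge0$.
For every measurable set $B$,
\begin{equation}\label{cov}
\mu\{Y\mid Y(\cdot+q)-y\in B\}=e^{\lambda(y-\tilde\psi\cdot q)}\mu(B)
\qquad(q\in\Z^n,\;y\in\Z).
\end{equation}
This is clear for $q=0$.
For $q=e_a$, substitute $Y(0)=Y(e_a)-b-g(a,0)$ in the weight.
The ratio of $g(a,0)$ then becomes $u_a/z_+$, and the remaining constant is the last expression
in (\ref{til}). The general case follows by composition.

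In particular $\mu$ is invariant under $\Theta:Y\mapsto Y(\cdot+m)-L$.
This map sends $(Z_i)$ to $(Z_{i+\ell})$, so it preserves $M$.
The increments $Y((l+1)m)-Y(lm)-L$ are independent and have variance $O(L)$.
Their means are at least $c\lambda L$ for $l\ge0$ and at most $-c\lambda L$ for $l<0$.
By the law of large numbers, $Z_i\to-\infty$ as $|i|\to\infty$ almost everywhere.

For a $\Theta$-invariant set $B$ put $\bar\mu(B)=\mu(B\cap F)$, where $F$ is a measurable set
meeting almost every $\Theta$-orbit exactly once.
By invariance this does not depend on $F$.
For instance, $F$ may be the set where the last maximizer lies in $[1,\ell]$, or the set
where the first one does.
Since $\bar\mu(M=h)=e^{-\lambda h}\bar\mu(M=0)$, we can define
\[
U(N)=\bar\mu(M=0)=(1-e^{-\lambda})\,\bar\mu(M\ge0).
\]

\begin{proposition}\label{pr:U}
If $K_0$ is large enough, then for every configuration
\[
\tfrac12\max_ye^{\lambda(y-\tilde\psi\cdot N(y))}\le U(N)\le
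C\max_ye^{\lambda(y-\tilde\psi\cdot N(y))},\qquad
\cL U\le\lambda\tilde\zeta\,U .
\]
\end{proposition}
\begin{proof}
Fix $y$ and consider the set on which $Y(N(y))\le y$ and
$Y(N(y)+lm)-lL>Y(N(y))$ for all $l\ne0$.
It lies in $\{M\ge0\}$ and meets each orbit at most once.
By (\ref{cov}) its measure is $e^{\lambda(y-\tilde\psi\cdot N(y))}(1-e^{-\lambda})^{-1}$
times the probability that $Y(lm)-Y(0)>lL$ for all $l\ne0$.
By the H\'ajek--R\'enyi inequality this probability is at least $1-C/K_0^2$, with
$C$ independent of $K_0$.
We fix $K_0$ so that it exceeds $1/2$. This proves the lower bound.

Every orbit in $\{M\ge0\}$ meets the set on which $Y(N(y))\le y$ for some $y\in[0,L-1]$.
Put $q_y=N(y)-N(0)$. By (\ref{cov}),
\[
U\le\E\max_{0\le y<L}e^{\lambda(y-\tilde\psi\cdot N(y))}\,
e^{\lambda(\tilde\psi\cdot q_y-Y(q_y)+Y(0))},
\]
where the expectation is over the array $g$.
The second factor is a mean one martingale in $y$, and its second moment is at most
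$e^{C\lambda^2L}$. Doob's inequality gives the upper bound.

Consider the map that adds one to $g_i$ and keeps $Y(q(i))$ fixed.
It lowers $Z_{i'}$ by one for $i'>i$ and fixes the other $Z_{i'}$.
It multiplies $\mu$ by $u_{a(i)}/z_-$.
Indeed, this is immediate if $q_{a(i)}(i)\ge0$. Otherwise $Y(0)$ increases by one, and the factor is
$e^\lambda u_{a(i)}/z_+$, which is the same number.
By (\ref{Z}) the map is a bijection between the sets in each of the following identities:
\begin{align}
\mu(M=0,\;i\text{ is the last maximizer})&=\frac{u_{a(i)}}{z_-}\,
\mu(M=0,\;i\text{ is a maximizer}),\label{b1}\\
\mu(M=0,\;i\text{ is the only maximizer})&=\frac{u_{a(i)}}{z_-}\,
\mu(M=0,\;i\text{ is the first maximizer}).\label{b2}
\end{align}

In the iTAZRP, Lemma \ref{le:M} shows that the transition $i$ increases $U$ by
\[
(1-e^{-\lambda})\,\bar\mu(M=-1,\text{ some maximizer is}\equiv i)
\le(e^\lambda-1)\,\mu(M=0,\;i\text{ is a maximizer}).
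\]
Multiply by $w_{a(i)}$, apply (\ref{b1}) and sum over $i\in[1,\ell]$.
The result is $\cL U\le(z_+-z_-)U$.
In the iTASEP the jump of particle $i$ decreases $U$ by at least
$(1-e^{-\lambda})\mu(M=0,\;i\text{ is the only maximizer})$, and this measure vanishes
if $i$ has no hole on its left.
Now (\ref{b2}) gives $\cL U\le(z_+^{-1}-z_-^{-1})U$.
In both cases the constant equals $\lambda\tilde\zeta$.
\end{proof}

\vspace{0.2cm}
{\em Proof of Theorem \ref{th:fl}}.
Put $\Gamma=\sqrt L+(t+\E|N(0,t)|)/L$, which is finite.
Apply the two propositions to the species up to $k$.
Proposition \ref{pr:V} gives $|\E\Delta_k(t)|\le C\Gamma$.
Proposition \ref{pr:U} shows that the periodic function
$\tilde H=y-\tilde\psi\cdot N-\tilde\zeta t$ satisfies
\[
\E\exp\Bigl(\lambda\max_y\tilde H(y,t)-\lambda\max_y\tilde H(y,0)\Bigr)\le C .
\]
By (\ref{til}), $|\tilde H-H_k|\le C(L+t+|N(0,t)|)/L$.
So the positive part of $\Delta_k(t)$ has mean at most $C\Gamma$, and therefore
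$\E|\Delta_k(t)|\le C\Gamma$.

Since $\osc H_k\le CL$ at all times, (\ref{H}) gives
$|N(0,t)|\le C(t+L+\sum_k|\Delta_k(t)|)$. Hence
\[
\sum_k\E|\Delta_k(t)|\le C\Bigl(\sqrt L+\frac tL+\frac1L\sum_k\E|\Delta_k(t)|\Bigr).
\]
For large $L$ the last term is absorbed by the left side.
\qed

\section{Valleys in the steady state}\label{sec:ss}

\subsection{Combinatorial formula}
In this subsection the multiplicities are arbitrary positive integers, with $\ell_n<L$ for the iTASEP.
A {\em row} of level $k$ is an arrangement of $\ell_k$ dots in $L$ cyclically ordered boxes,
with at most one dot per box for the iTASEP.
Its {\em obstacles} are the $L$ borders between boxes for the iTAZRP, and the empty boxes for the iTASEP.

A $(k-1)$-species configuration $\sigma'$ colors a row as follows.
For $a=1,\ldots,k-1$ in turn, each particle of species $a$ sends out a line of color $a$.
The line from a particle at site $y$ starts in the box $y+1-b$ and runs to the right until it finds an
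uncolored dot. It ends there and gives that dot the color $a$.
The $m_k$ remaining dots get the color $k$.
The colored row is a $k$-species configuration.
An obstacle has the weight $u_a$ if $a$ is the least color of a line crossing it, and the weight $u_k$
if no line crosses it. The weight of the row is the product over its obstacles.
The colors and the weight do not depend on the order in which lines of the same color are drawn.

\begin{theorem}[{\cite[Theorem 4.1]{KMO} for the iTAZRP; \cite{AL,AM} for the iTASEP}]\label{th:mlq}
Starting from the empty configuration, color rows of levels $1,\ldots,n$ in succession.
The steady state probability of $\sigma$ is proportional to the sum, over all sequences of
rows that end in $\sigma$, of the product of their weights.
\end{theorem}

The next lemma turns a row into conditioned geometric variables.

\begin{lemma}\label{le:enc}
For each $\sigma'$ there is a bijection from the rows of level $k$ to the arrays of
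nonnegative integers
\[
g(a,i)\;\;(a<k,\;i\in[1,m_a]),\qquad g(k,i)\;\;(i\in[0,m_k])
\]
with sum $L-b\ell_k-(1-b)$. It has the following properties.
\begin{enumerate}
\item The weight of the row is $u_k^{1-b}\prod u_a^{g(a,i)}$.
\item The dots of each color $a$ can be labeled $(a,1),\ldots,(a,m_a)$ in cyclic order so that the
length of every arc of boxes is $\sum(b+g(a,i))+O(1+\max g)$, the sum being taken over its dots.
\item For $a<k$, the positions of the dots of colors up to $a$ are determined by $\sigma'$ and the
entries of colors up to $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Label the lines of each color in the order of their starting boxes, breaking ties in a fixed way.
No line crosses the right border of a box that contains a dot of color $k$.
Cut the ring at such a border, and reconnect the lines of each color so that they end in the order
in which they start. This preserves the number of lines of each color at every place.
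A dot of color $a<k$ takes the label of its line.
Among the lines present at a given place, the {\em head} is the earliest one of the least color.
Charge every crossed obstacle to the head, and let $g(a,i)$ be the number of obstacles
charged to the line $(a,i)$.

Next read the dots of color $k$ and the uncrossed obstacles from box $1$ to box $L$,
each border coming after the box on its left.
For the iTAZRP this word ends with an obstacle, which we delete.
The dots cut the word into $m_k+1$ blocks of obstacles. Let their lengths be
$g(k,0),\ldots,g(k,m_k)$.
The sum of the array and (1) are now clear.
The obstacles counted by one entry lie between two consecutive dots of its color. This gives (2).

Fix $a<k$ and consider only the lines of colors up to $a$.
Assign to each line $b+g$ units of work, one for each obstacle charged to it and, if $b=1$, one for its dot.
Let $A_y$ be the work of the lines starting in box $y$.
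Let $S_y$ be the work that the lines present in box $y$ have left on entering it.
If $S_y>0$, then exactly one unit is spent in box $y$ or at its right border. Hence
\[
S_{y+1}=\max(S_y-1,0)+A_{y+1}.
\]
Since $S$ vanishes at a box with a dot of color $k$, it follows that
$S_y=\max_{l\ge0}(A_y+\cdots+A_{y-l}-l)$.
So $\sigma'$ and the entries of colors up to $a$ determine a border that none of these lines crosses.

From that border the lines can be reconstructed box by box.
A head with no charges left ends in the current box; for the iTAZRP one then repeats this step with the next head.
A head with charges left crosses the next obstacle, and so do all other lines that are still present.
Indeed, lines of one color end in order, and a line leaves a box only if
no dot there has a larger color. This proves (3).

For $a=k-1$ the reconstruction also gives the uncrossed places, and the $g(k,i)$ then give the remaining dots.
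So the map is injective.
Both sets have $\binom{L-1+\ell_k}{\ell_k}$ elements if $b=0$, and $\binom{L}{\ell_k}$ elements if $b=1$.
\end{proof}

By (1), the total weight of the rows does not depend on $\sigma'$.
Therefore the $k$-species steady state is obtained by drawing $\sigma'$ from the $(k-1)$-species
steady state and, independently, an array of geometric variables with ratios $u_a/z_k$
conditioned on their sum.
This sum is within $O(1)$ of its mean.

\subsection{Oscillation and valleys}
We return to the sectors (\ref{adm}).

\begin{corollary}\label{co:osc}
In the steady state, $\E\osc\hat N_a\le C\sqrt L$ for every $a\in[1,n]$.
\end{corollary}
\begin{proof}
The species up to $k$ are in the $k$-species steady state.
By (\ref{mean}), (\ref{H}) and Lemma \ref{le:enc} (2), $\osc H_k\le C(1+\Xi)$.
Apply Lemma \ref{le:geo} for each $k$ and invert (\ref{H}).
\end{proof}

We call the configuration of the species below $n$ the {\em lower configuration}.
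It is {\em regular} if $\osc\hat N_a\le R\sqrt L$ for all $a<n$.
Here $R$ is fixed so that this has steady state probability at least $0.99$.

Let $K>0$ and $r=\lceil K\sqrt L\rceil$.
Consider the $(n+1)$-species process with $w_{n+1}=w_n$ and multiplicities
\begin{equation}\label{ext}
(m_1,\ldots,m_{n-1},\,m_n-r,\,2r).
\end{equation}
Let $H^+$ be the mode $H_n$ of the $n$-species configuration obtained by merging
the species $n$ and $n+1$.

\begin{proposition}\label{pr:val}
For all $K,A>0$ there is $p>0$ such that, for large $L$, the following event has steady state
probability at least $p$ in the sector (\ref{ext}).
The lower configuration is regular, and there is an arc $I$ of bonds such that
\begin{enumerate}
\item $y\in I$ whenever the site $y$ holds a particle of species $n+1$,
\item $\max H^+\ge\max_IH^++A\sqrt L$.
\end{enumerate}
\end{proposition}
\begin{proof}
Generate the configuration from an $n$-species configuration $\sigma'$ and an array $g$ of level $n+1$.
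The colors $n$ and $n+1$ have the same ratio, so Lemma \ref{le:geo} applies if we count them as one color.
Let $\mathcal F$ be generated by $\sigma'$ and the entries of the colors other than $n$.
By Lemma \ref{le:enc} (3), $\mathcal F$ determines the lower configuration.
So the following event belongs to $\mathcal F$, and it has probability at least $1/2$ if $C$ is large:
the lower configuration is regular, the centered counting functions of $\sigma'$ have oscillation
at most $C\sqrt L$, and every run of a color other than $n$ has absolute excess at most $C\sqrt L$.
We work on this event. The total excess of color $n$ is then $O(\sqrt L)$ as well.

Put $m'=m_n-r$.
Given $\mathcal F$, the $m'$ entries $g(n,i)$ are uniformly distributed among all arrays with their sum.
Let $B(i)$ be their $i$-th partial sum minus $i/m'$ times their total.
After diffusive scaling, the subsequential limits of $B$ are Brownian bridges with variance
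between $c$ and $C$. This is the invariance principle for exchangeable variables \cite[Section 24]{Bi}.
Let $A'$ be a large number. With conditional probability at least $2p$, where $p=p(A')>0$,
\[
\bigl|B(i)-A'\sqrt L\,\dist(i/m',\Z)\bigr|\le\sqrt L\qquad(i\in[0,m']).
\]
Assume this too. In the rest of the proof the constants do not depend on $A'$.

We have $\max g=O(\sqrt L)$.
Let $i(y)$ be the label of the last dot of color $n$ before the bond $y$, lifted to a nondecreasing
function with $i(y+L)=i(y)+m'$. By Lemma \ref{le:enc} (2),
\begin{equation}\label{tent}
H^+(y)=\mathrm{const}+A'\sqrt L\,\dist(i(y)/m',\Z)+O(\sqrt L).
\end{equation}
Across a site with $s$ particles, $H^+$ drops by at least $cs-1$.
So the steps of $i(y)$ are $o(m')$, and the distance in (\ref{tent}) comes within $o(1)$ of both
$0$ and $1/2$.

Let $\Lambda_a(y)\ge0$ be the number of lines of color $a\le n$ that cross the bond $y$.
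Up to a constant, it is the counting function of their starting points minus that of their dots.
The starting points are given by $\sigma'$, and there are only $2r$ dots of color $n+1$. Hence
\[
H^+(y)=\mathrm{const}+\sum_{a\le n}\psi_a\Lambda_a(y)+O(\sqrt L),
\]
where $\psi_a>0$ are the coefficients of $H^+$.
If the site $y$ holds a particle of species $n+1$, all $\Lambda_a(y)$ vanish.
Thus $H^+(y)\le\min H^++O(\sqrt L)$.
By (\ref{tent}), every such $y$ lies in
\[
I=\{y\mid\dist(i(y)/m',\Z)\le C/A'\},
\]
which is an arc of the ring.
Again by (\ref{tent}), $\max H^+-\max_IH^+\ge(A'/2-C)\sqrt L$.
It remains to take $A'$ large enough.
\end{proof}

\section{Coupling}\label{sec:co}

\subsection{Common clocks and geodesics}
We drive all configurations by the same independent Poisson clocks.
For the iTAZRP there is a clock $(y,a,j)$ of rate $w_a$ for each site $y$, species $a$
and integer $0\le j\le2L/\kappa$.
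It has an effect only if the site holds more than $j$ particles of species $a$.
Then all but $j$ of them hop, together with all particles of larger species.
For the iTASEP there is a clock $(y,a)$ of rate $w_a$.
It lets a particle of species $a$ at the site $y+1$ jump, if the rules permit.

\begin{theorem}\label{th:co}
For any two initial configurations in a sector (\ref{adm}), the probability that they still differ
at time $t$ is at most $2\exp(-ct/L^{3/2})$.
\end{theorem}

We use induction on $n$, the case of no species being trivial.
By the induction hypothesis we can fix $T$ with $L^{3/2}\le T\le CL^{3/2}$ such that,
from any start, the law of the lower configuration at times $t\ge T$ is within $0.01$
of its steady state in total variation.
At each such time it is regular with probability at least $0.98$.

Consider copies of the process that share the lower configuration.
Their {\em top configurations} $\tau$, those of species $n$, may have different numbers of particles.
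These numbers will be within $L^{3/4}$ of $m_n$, so the preceding sections apply with $\kappa/2$.
Give the bond $y$ the label
\[
x=x(y,t)=y-b\sum_{a<n}N_a(y,t),\qquad\text{and put}\quad D(x,t)=-N_n(y,t).
\]
For the iTASEP this deletes the sites occupied by lower species.
Put $L'=L-b\ell_{n-1}$ and $\tau_x=D(x-1)-D(x)$. Then $\tau$ is $L'$-periodic.
The height $D$ changes only through updates, made at all $x$ in one class modulo $L'$, of the form
\begin{equation}\label{upd}
\begin{aligned}
D(x)&\leftarrow\max\{D(x),\,D(x-1)-j\}&&\text{for the iTAZRP},\\
D(x)&\leftarrow\max\{D(x-1)-1,\,D(x+1)\}&&\text{for the iTASEP}.
\end{aligned}
\end{equation}
The first occurs when the clock $(x,n,j)$ rings, and with $j=0$ when a particle of lower species leaves the site $x$.
The second occurs when the clock $(y,n)$ rings and neither $y$ nor $y+1$ holds a lower species.
So all copies undergo the same updates.
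They commute with adding a constant to $D$, and we normalize $D$ freely.

The updates preserve the sitewise order $\tau^-\le\tau^+$.
For such a pair, regard $\tau^-$ as species $n$ and $\tau^+-\tau^-$ as species $n+1$.
Together with the lower configuration they then evolve as the $(n+1)$-species process with $w_{n+1}=w_n$.

A {\em path} is traced backward in time from $(x,t)$.
At each update of its current position it moves to the position in one of the two terms of (\ref{upd}),
and it collects the constant in that term as weight.
Then $D(x,t)$ is the maximum over paths of $D(\text{origin},0)$ plus the total weight.
A maximizing path is a {\em $D$-geodesic}.
Steps have length at most one, and adjacent positions are never updated together.
So two paths cannot exchange their order without meeting.

\begin{lemma}\label{le:cross}
If a $D$-geodesic ending at $(x,t)$ meets a $D'$-geodesic ending at $(x-1,t)$,
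then $\tau_x(t)\ge\tau'_x(t)$.
\end{lemma}
\begin{proof}
Let $o$ be a meeting point, and let $\omega,\omega'$ be the weights of the two paths after $o$.
Then $D(x,t)=D(o)+\omega$ and $D(x-1,t)\ge D(o)+\omega'$.
Likewise $D'(x-1,t)=D'(o)+\omega'$ and $D'(x,t)\ge D'(o)+\omega$.
Hence $\tau_x\ge\omega'-\omega\ge\tau'_x$.
\end{proof}

\subsection{Ordering of different densities}
For a top configuration with $\varrho L'$ particles, let $j_n$ be given by (\ref{zj}) with
$\rho_n=\varrho L'/L$, and put $f(\varrho)=j_n+b\varrho\sum_{a<n}j_a$.
By Lemma \ref{le:cv} and compactness, $c\le f''\le C$.
Define
\begin{equation}\label{Dh}
\hat D(x,t)=D(x,t)+\varrho x-f(\varrho)t
=-\hat N_n(y,t)-b\varrho\sum_{a<n}\hat N_a(y,t).
\end{equation}

\begin{lemma}\label{le:max}
There is $C_1$ with the following property.
If the initial lower configuration is regular and $t\in\{T,2T\}$, then for each initial top configuration
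\[
\PP\bigl(|\max\hat D(\cdot,t)-\max\hat D(\cdot,0)|\le C_1\sqrt L\bigr)\ge0.97 .
\]
\end{lemma}
\begin{proof}
By Theorem \ref{th:fl} and the choice of $T$, with probability at least $0.97$ all $\Delta_k(t)$
are $O(\sqrt L)$ and the lower configuration is regular at time $t$.
Then for $k<n$ the maximum and the oscillation of $H_k$ are $O(\sqrt L)$ at the times $0$ and $t$.
So $\hat N_a=O(\sqrt L)$ for $a<n$ at these times.
By (\ref{H}) and (\ref{Dh}), $H_n=\psi_n(\zeta_n)\hat D+O(\sqrt L)$, and the bound on $\Delta_n(t)$ gives the claim.
\end{proof}

\begin{lemma}\label{le:ord}
There is $K$ with the following property.
If the initial lower configuration is regular and $\tau$ has at least $K\sqrt L$ more particles than $\tau'$,
then $\PP(\tau(T)\ge\tau'(T))\ge0.82$.
\end{lemma}
\begin{proof}
Let $D$ have density $\varrho$, and normalize it so that $\max\hat D(\cdot,0)=0$.
Put $s=\lceil\sqrt L\rceil/L'$, and run also the copies with
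$W^\pm(x,0)=\lceil-(\varrho\pm s)x\rceil$.
With probability at least $0.91$ the bound of Lemma \ref{le:max} at time $T$ holds for $D$, $W^+$ and $W^-$.
Assume this.

Let $x$ maximize $\hat D(\cdot,T)$, and let $x_0$ be the origin of a $D$-geodesic ending at $(x,T)$.
Using the same path for $W^\pm$ gives $W^\pm(x,T)\ge D(x,T)\mp sx_0$. Therefore
\[
f(\varrho\pm s)T-(\varrho\pm s)x+C\sqrt L\;\ge\;f(\varrho)T-\varrho x\mp sx_0 .
\]
Since $s^2T=O(\sqrt L)$, Taylor's formula yields
\begin{equation}\label{org}
|x-x_0-f'(\varrho)T|\le CL .
\end{equation}
The translates of this geodesic by multiples of $L'$ are geodesics.
From any other endpoint, follow a geodesic backward, and if it meets one of the two neighboring translates,
continue along that translate.
Thus every endpoint has a geodesic satisfying (\ref{org}), with a larger $C$.

With probability at least $0.82$ this holds for both $D$ and $D'$.
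We have $(f'(\varrho)-f'(\varrho'))T\ge cKL$.
So for large $K$ the $D$-geodesic ending at $(x,T)$ starts to the left of the $D'$-geodesic
ending at $(x-1,T)$, for every $x$.
They must meet, and Lemma \ref{le:cross} applies.
\end{proof}

From now on $K$ is this constant and $r=\lceil K\sqrt L\rceil$.

\begin{lemma}\label{le:osc}
There is $C_2$ such that $\PP(\osc\hat D(\cdot,2T)\le C_2\sqrt L)\ge0.78$
for every initial configuration with $m_n$ top particles.
\end{lemma}
\begin{proof}
At time $T$ start another top configuration $\tau^+$ with $m_n+r$ particles.
Draw it from the steady state conditioned on the present lower configuration.
The joint law of the two is then within $0.01$ of the steady state, and it remains so.
By Corollary \ref{co:osc} and (\ref{Dh}), $\osc\hat D^+(\cdot,2T)\le C\sqrt L$ with probability at least $0.98$.
By the choice of $T$ and Lemma \ref{le:ord}, $\tau(2T)\le\tau^+(2T)$ with probability at least $0.8$.
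In that case $\osc\hat D\le\osc\hat D^++2r$.
\end{proof}

\subsection{Forgetting a valley}

\begin{lemma}\label{le:forget}
There is $A$ with the following property.
Suppose that a lower configuration and a pair $\tau^-\le\tau^+$ with $m_n\mp r$ particles belong to
the event of Proposition \ref{pr:val}.
Let $\tau$ and $\tau'$ lie between $\tau^-$ and $\tau^+$ and have $m_n$ particles each.
Then $\PP(\tau(2T)=\tau'(2T))\ge1/2$.
\end{lemma}
\begin{proof}
Let $J$ be the $L'$-periodic set of labels of the bonds in $I$.
The configurations $\tau$ and $\tau'$ agree at all sites $y\notin I$, and these sites form an arc.
So we can normalize $D$ and $D'$ to agree outside $J$ at time $0$.
Let $D^*$ be the copy started from $\max(D,D')$, which also has $m_n$ particles.

On one period, $D^*(\cdot,0)$ differs from the height of $\tau^+$ by a constant plus $O(r)$.
Since the lower configuration is regular, (\ref{H}), (\ref{Dh}) and Proposition \ref{pr:val} (2) give
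\[
\max\hat D^*(\cdot,0)\ge h+(cA-C)\sqrt L,\qquad\text{where}\quad h=\max_J\hat D^*(\cdot,0).
\]
Run one more copy, started from $W(x,0)=\lceil h-\varrho x\rceil$ with $\varrho=m_n/L'$.
It satisfies $W(\cdot,0)\ge D^*(\cdot,0)$ on $J$.
By Lemmas \ref{le:max} and \ref{le:osc}, with probability at least $0.72$,
\begin{align*}
\max\hat W(\cdot,2T)&\le h+1+C_1\sqrt L,\\
\min\hat D^*(\cdot,2T)&\ge h+(cA-C-C_1-C_2)\sqrt L .
\end{align*}
For large $A$ this gives $W(\cdot,2T)<D^*(\cdot,2T)$ everywhere.
A $D^*$-geodesic ending at $(x,2T)$ with origin in $J$ would give $W(x,2T)\ge D^*(x,2T)$.
So all these geodesics start outside $J$, where $D=D'=D^*$.
It follows that $D,D'\ge D^*$ at time $2T$.
The reverse inequalities hold by monotonicity of (\ref{upd}).
\end{proof}

\vspace{0.2cm}
{\em Proof of Theorem \ref{th:co}}.
Take $A$ from Lemma \ref{le:forget} and $p$ from Proposition \ref{pr:val}.
Besides the two given copies, run with the same clocks a lower configuration and a pair
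$\tau^-\le\tau^+$ started from the steady state of the sector (\ref{ext}).
This triple is stationary.

By the induction hypothesis, the three lower configurations agree after a time $CL^{3/2}$
with probability at least $1-p/4$.
Suppose that they do, and let $\tau,\tau'$ be the top configurations of the given copies.
In each further interval of length $2T$, each of the four relations
\[
\tau^-\le\tau,\qquad\tau\le\tau^+,\qquad\tau^-\le\tau',\qquad\tau'\le\tau^+
\]
becomes true with conditional probability at least $0.8$.
This follows from the choice of $T$ and Lemma \ref{le:ord}.
Once true, a relation stays true.
So there is a deterministic time $t_1\le CL^{3/2}$ at which, with probability at least $1-p/2$,
the lower configurations agree and all four relations hold.

By stationarity, the event of Proposition \ref{pr:val} occurs at time $t_1$ with probability at least $p$.
With probability at least $p/2$ both events occur.
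Lemma \ref{le:forget} and the Markov property then show that the two copies agree at time $t_1+2T$
with probability at least $p/4$.
This bound is uniform in the initial configurations.
Hence they differ at time $t$ with probability at most $(1-p/4)^{\lfloor t/(t_1+2T)\rfloor}$.
\qed

\section{A slow eigenvalue}\label{sec:be}

Species $1$ is autonomous, so every eigenvalue of the one-species generator is an eigenvalue of $\cL$.
We show that the Bethe state of \cite{GS,GM} exists for both models.
Similar asymptotics of Bethe roots appear in \cite{BL}.

\begin{proposition}\label{pr:E}
For $n=1$, the generator has an eigenvalue $E\ne0$ with $|\mathrm{Re}\,E|\le CL^{-3/2}$.
\end{proposition}
\begin{proof}
{\it Step} 1.
We may take $w_1=1$. Put $\ell=m_1$, $G=L-b\ell$ and $x_k=X_k-bk$.
Then $x_k\le x_{k+1}$ and $x_{k+\ell}=x_k+G$.
Let $Q(\xi)=\xi^\ell(1-\xi)^G$, and let $\xi_1,\ldots,\xi_\ell$ be distinct roots of $Q(\xi)=\omega$,
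where $\omega\ne0$. Put
\[
{\bf e}(x,k)=\bigl(\xi_j^{-k}(1-\xi_j)^{-x}\bigr)_{j=1}^\ell,\qquad
\Psi=\det\bigl({\bf e}(x_1,1),\ldots,{\bf e}(x_\ell,\ell)\bigr).
\]
For $x_1=\cdots=x_\ell$ this is a nonzero multiple of a Vandermonde determinant. One has
\[
{\bf e}(x,k)-{\bf e}(x-1,k)={\bf e}(x,k-1),\qquad{\bf e}(x+G,k+\ell)=\omega^{-1}{\bf e}(x,k).
\]
Suppose $x_k=x_{k+1}$. By these relations, raising $x_k$ by one has the same effect on $\Psi$ as raising both,
and lowering $x_{k+1}$ by one has no effect. This includes the case $k=\ell$.
The first rule, used repeatedly, is the joint hopping in the iTAZRP. The second is the exclusion in the iTASEP.
Since $\sum_k\Psi(\ldots,x_k\pm1,\ldots)=\sum_j(1-\xi_j)^{\mp1}\Psi$, we get
\[
\cL\Psi=E\Psi,\qquad E=\sum_j\mathcal E(\xi_j),\qquad
\mathcal E(\xi)=\begin{cases}\xi/(1-\xi)&\text{for the iTAZRP},\\-\xi&\text{for the iTASEP}.\end{cases}
\]
The function $\Psi$ is unchanged by the renumbering $X_k\mapsto X_{k+1}$, and so is a function of the configuration,
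provided that
\begin{equation}\label{per}
\prod_j\xi_j(1-\xi_j)^{-b}=(-1)^{\ell-1}\omega .
\end{equation}

{\it Step} 2.
Let $\xi_*=\ell/(\ell+G)$, the critical point of $Q$ in $(0,1)$.
Put $\omega=-e^\nu Q(\xi_*)$, where $\nu$ ranges over a compact subset of the strip $|\mathrm{Im}\,\nu|<1$.
All roots of $Q=\omega$ are then simple.
On the circle $\xi=\xi_*e^{i\vartheta}$, $|\vartheta|\le\pi$, we have
$|Q(\xi)|\ge Q(\xi_*)e^{cL\vartheta^2}$ and $\arg Q(\xi)=O(L|\vartheta|^3)$.
So $\omega/Q$ stays at a positive distance from $[1,\infty)$, and
$\log(1-\omega/Q)=O(e^{-cL\vartheta^2})$ there.
By the argument principle there are $\ell$ roots inside the circle.
For $\Phi$ analytic in the unit disc with $\Phi(0)=0$,
\begin{equation}\label{res}
\sum_{\text{inside}}\Phi(\xi)=-\frac1{2\pi i}\oint\Phi'(\xi)\log\Bigl(1-\frac\omega{Q(\xi)}\Bigr)d\xi .
\end{equation}
Also $\prod_{\text{inside}}\xi(1-\xi)^{G/\ell}=(-1)^{\ell-1}\omega$.
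Indeed, the ratio of the two sides is an $\ell$-th root of unity. It varies continuously, and tends to $1$,
as $\omega$ moves radially to $0$.

Near $\xi_*$ introduce the coordinate $s$ with $\log Q(\xi)=\log Q(\xi_*)-s^2/2$ and
$\xi=\xi_*+\alpha s/\sqrt L+O(s^2/L)$, where $c\le\alpha\le C$.
With principal square roots, $s=-\sqrt{-2\nu-2\pi i}$ gives a root $\xi'$ inside the circle, and
$s=\sqrt{-2\nu+2\pi i}$ gives a root $\xi''$ outside it.
They satisfy $\log Q(\xi'')-\log Q(\xi')=-2\pi i$.
Take for $\xi_1,\ldots,\xi_\ell$ the inside roots with $\xi'$ replaced by $\xi''$.
Then $\prod_j\xi_j(1-\xi_j)^{G/\ell}=(-1)^{\ell-1}\omega e^{-2\pi i/\ell}$.
With $\varphi(\xi)=-\log(1-\xi)$, condition (\ref{per}) therefore follows from
\begin{equation}\label{mom}
\sum_j\varphi(\xi_j)=2\pi i/L .
\end{equation}

By (\ref{res}) and dominated convergence, the left side of (\ref{mom}) minus the right side, multiplied by
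$(1-\xi_*)\sqrt L/\alpha$, converges locally uniformly in the strip to
\[
\sqrt{-2\nu+2\pi i}+\sqrt{-2\nu-2\pi i}-\frac1{2\pi}\int_\R\log\bigl(1+e^{\nu-s^2/2}\bigr)ds .
\]
The convergence is uniform in the density.
For real $\nu$ this limit is real. It tends to $+\infty$ as $\nu\to-\infty$ and to $-\infty$ as $\nu\to+\infty$,
so it has a real zero.
By Hurwitz's theorem, (\ref{mom}) has a solution $\nu$ near this zero for all large $L$.

{\it Step} 3.
Rotating the ring by one site multiplies $\Psi$ by $e^{2\pi i/L}$.
So $\Psi$ is not constant, and $E\ne0$ by Theorem \ref{th:co}.
Choose real bounded $\gamma_1,\gamma_2$ such that
\[
\mathcal E'-\gamma_1\varphi'-\gamma_2L^{-1}Q'/Q=O(|\xi-\xi_*|^2).
\]
We have $\oint(Q'/Q)\log(1-\omega/Q)\,d\xi=\oint d\,\mathrm{Li}_2(\omega/Q)=0$.
Thus (\ref{res}) shows that the sum of $\mathcal E-\gamma_1\varphi$ over the inside roots is $O(L^{-3/2})$.
Replacing $\xi'$ by $\xi''$ changes this sum by $-2\pi i\gamma_2/L+O(L^{-3/2})$.
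By (\ref{mom}),
\[
E=2\pi i(\gamma_1-\gamma_2)/L+O(L^{-3/2}).\qedhere
\]
\end{proof}

\vspace{0.2cm}
{\em Proof of Theorem \ref{th:main}}.
Theorem \ref{th:co} gives the upper bound on $d(t)$.
If $\cL\Psi=E\Psi$ with $\Psi\ne0$ and $E\ne0$, then $\Psi$ has mean zero under $\pi$. Hence
\[
e^{t\,\mathrm{Re}E}\|\Psi\|_\infty=\|P_t\Psi\|_\infty\le2d(t)\|\Psi\|_\infty .
\]
Letting $t\to\infty$ gives $\mathrm{gap}\ge cL^{-3/2}$.
Taking $E$ from Proposition \ref{pr:E} gives $\mathrm{gap}\le CL^{-3/2}$ and the lower bound on $d(t)$.
\qed

\section{Discussion}\label{sec:d}

Theorem \ref{th:main} fixes the orders of the mixing time and the gap, but not their prefactors.
It is natural to conjecture that on the time scale $L^{3/2}$ the modes $H_1,\ldots,H_n$
converge to independent copies of the periodic KPZ fixed point \cite{BLL},
and that the slowest of them governs the mixing. We have not proved this.
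Another open case is the exclusion process with two families of rates \cite{Ca},
which contains the totally asymmetric Arndt--Heinzel--Rittenberg model considered in \cite{FSS,CGHSU}.
For generic rates no species of that model is autonomous, so the induction in Section \ref{sec:co}
would have to be replaced by another argument.

\begin{thebibliography}{99}

\bibitem{ACS} A.~Aggarwal, I.~Corwin and D.~Schmid,
Periodic directed landscape, arXiv:2607.18104.

\bibitem{AKSS} C.~Arita, A.~Kuniba, K.~Sakai and T.~Sawabe,
Spectrum of a multi-species asymmetric simple exclusion process on a ring,
J. Phys. A {\bf 42} (2009) 345002.

\bibitem{AM} C.~Arita and K.~Mallick,
Matrix product solution of an inhomogeneous multi-species TASEP,
J. Phys. A {\bf 46} (2013) 085002.

\bibitem{AL} A.~Ayyer and S.~Linusson,
An inhomogeneous multispecies TASEP on a ring,
Adv. Appl. Math. {\bf 57} (2014) 21--43.

\bibitem{BLL} J.~Baik, Y.~Liao and Z.~Liu,
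Periodic KPZ fixed point with general initial conditions, arXiv:2603.01964.

\bibitem{BL} J.~Baik and Z.~Liu,
Fluctuations of TASEP on a ring in relaxation time scale,
Comm. Pure Appl. Math. {\bf 71} (2018) 747--813.

\bibitem{BBS} M.~Bal\'azs, O.~Busani and T.~Sepp\"al\"ainen,
Local stationarity of exponential last passage percolation, arXiv:2001.03961.

\bibitem{BEMSS} E.~Bates, E.~Emrah, J.~Martin, T.~Sepp\"al\"ainen and E.~Sorensen,
Permutation invariance in last-passage percolation and the distribution of the Busemann process,
arXiv:2506.12641.

\bibitem{Bi} P.~Billingsley,
{\it Convergence of probability measures}, Wiley, New York (1968).

\bibitem{Ca} L.~Cantini,
Inhomogenous multispecies TASEP on a ring with spectral parameters, arXiv:1602.07921.

\bibitem{CZ} L.~Cantini and A.~Zahra,
Hydrodynamic behavior of the 2-TASEP, arXiv:2201.11982.

\bibitem{CP} E.~Cator and L.~P.~R.~Pimentel,
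On the local fluctuations of last-passage percolation models,
Stochastic Process. Appl. {\bf 125} (2015) 538--551.

\bibitem{CGHSU} Z.~Chen, J.~de Gier, I.~Hiki, T.~Sasamoto and M.~Usui,
Limiting current distribution for a two species asymmetric exclusion process,
Comm. Math. Phys. {\bf 395} (2022) 59--142.

\bibitem{DJLS} B.~Derrida, S.~A.~Janowsky, J.~L.~Lebowitz and E.~R.~Speer,
Exact solution of the totally asymmetric simple exclusion process: shock profiles,
J. Stat. Phys. {\bf 73} (1993) 813--842.

\bibitem{DM} A.~Dvoretzky and Th.~Motzkin,
A problem of arrangements, Duke Math. J. {\bf 14} (1947) 305--313.

\bibitem{EJS} E.~Emrah, C.~Janjigian and T.~Sepp\"al\"ainen,
Right-tail moderate deviations in the exponential last-passage percolation, arXiv:2004.04285.

\bibitem{FM} P.~A.~Ferrari and J.~B.~Martin,
Stationary distributions of multi-type totally asymmetric exclusion processes,
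Ann. Probab. {\bf 35} (2007) 807--832.

\bibitem{FG} P.~L.~Ferrari and S.~Gernholt,
Decoupling and decay of two-point functions in a two-species (T)ASEP, arXiv:2504.00765.

\bibitem{FSS} P.~L.~Ferrari, T.~Sasamoto and H.~Spohn,
Coupled Kardar--Parisi--Zhang equations in one dimension,
J. Stat. Phys. {\bf 153} (2013) 377--399.

\bibitem{GM} O.~Golinelli and K.~Mallick,
Spectral gap of the totally asymmetric exclusion process at arbitrary filling,
J. Phys. A {\bf 38} (2005) 1419--1425.

\bibitem{GK} Y.~Gu and T.~Komorowski,
KPZ on torus: Gaussian fluctuations, arXiv:2104.13540.

\bibitem{GS} L.-H.~Gwa and H.~Spohn,
Bethe solution for the dynamical-scaling exponent of the noisy Burgers equation,
Phys. Rev. A {\bf 46} (1992) 844--854.

\bibitem{KMO} A.~Kuniba, S.~Maruyama and M.~Okado,
Inhomogeneous generalization of multispecies totally asymmetric zero range process,
J. Stat. Phys. {\bf 164} (2016) 952--968, arXiv:1602.00764.

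\bibitem{LW} T.~Lam and L.~Williams,
A Markov chain on the symmetric group that is Schubert positive?,
Exp. Math. {\bf 21} (2012) 189--192.

\bibitem{R} E.~M.~Rains,
A mean identity for longest increasing subsequence problems, arXiv:math/0004082.

\bibitem{SS} D.~Schmid and A.~Sly,
Mixing times for the TASEP on the circle, arXiv:2203.11896.

\bibitem{W} R.~R.~Weber,
The interchangeability of $\cdot/M/1$ queues in series,
J. Appl. Probab. {\bf 16} (1979) 690--695.

\end{thebibliography}

\end{document}
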